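\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\rm{(\arabic*)},leftmargin=*}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tame}{Tame}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
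\newtheorem{maintheorem}{Theorem}
\newtheorem{mainproposition}{Proposition}
\renewcommand{\themainproposition}{\Alph{mainproposition}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\subjclass[2020]{14R10, 37F80, 13N15}
\title[Dynamical degrees of tame and wild automorphisms]{Dynamical degrees of tame and wild automorphisms of the affine $3$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the set of dynamical degrees of all tame automorphisms of $\A^3$ in characteristic zero. It consists of the positive integers and of the quadratic weak Perron numbers whose norm has a divisor lying between the number and its conjugate. In particular, it does not contain $(5+\sqrt5)/2$. The main step is a stability theorem: every tame automorphism has a conjugate that either preserves a linear projection or is algebraically stable for some positive weights. We also show that the full group $\Aut(\A^3)$ has many more dynamical degrees. Among the quadratic Perron numbers with a positive conjugate, a positive proportion come from automorphisms of $\A^3$, while those that come from tame automorphisms have density zero.
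\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Dynamical degrees of tame automorphisms}
Throughout the text, $\kk$ is a field of characteristic zero, $R=\kk[x_1,x_2,x_3]$ and $\NN=\{0,1,2,\ldots\}$. An automorphism of $\A^3=\A^3_\kk$ is written as a triple $f=(f_1,f_2,f_3)$ of elements of $R$. Its degree is $\deg(f)=\max_i\deg(f_i)$, and its \emph{dynamical degree} is
\[
\lambda(f)=\lim_{r\to\infty}\deg(f^r)^{1/r}.
\]
This number is invariant under conjugation, even by birational maps. The affine and the triangular automorphisms generate the group $\Tame(\A^3)$ of \emph{tame} automorphisms. The other automorphisms are called \emph{wild}; they exist by the theorem of Shestakov and Umirbaev \cite{SU}.

Blanc and van Santen \cite[Theorem 1]{BvS} computed the dynamical degrees of the products of one affine and one triangular automorphism of $\A^3$. Our first result treats products of arbitrary length.

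\begin{maintheorem}\label{Thm:Tame}
The set of dynamical degrees of all tame automorphisms of $\A^3$ is
\[
\left\{\left.\frac{a+\sqrt{a^2-4rs}}{2}\ \right|\ a,r,s\in\ZZ,\ a\ge0,\ r\ge1,\ r+s\le a\right\}.
\]
\end{maintheorem}

Recall that an algebraic integer $\lambda\ge1$ is a \emph{weak Perron number} if none of its Galois conjugates has modulus larger than $\lambda$. The set in Theorem~\ref{Thm:Tame} consists of the positive integers and of the quadratic weak Perron numbers $\lambda$ with the following property, where $\lambda'$ denotes the conjugate of $\lambda$:
\[
\text{the integer $\lambda\lambda'$ has a positive divisor $r$ such that $\lambda'\le r\le\lambda$.}
\]
If $\lambda'<0$, one can take $r=1$. If $\lambda'>0$, the condition can fail. The table lists all pairs of positive integers $(a,b)$ with $a\le10$ and $a^2>4b$ such that the largest root of $x^2-ax+b$ is \emph{not} the dynamical degree of a tame automorphism of $\A^3$.
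\[
\begin{array}{|c|c|c|c|c|c|c|}
\hline
a&5&6&7&8&9&10\\
\hline
b&5&7&7,11&11,13,14&11,13,17,19&11,13,17,19,22,23\\
\hline
\end{array}
\]

Theorem~\ref{Thm:Tame} settles the two questions of \cite{BvS} for the group $\Tame(\A^3)$. The first one \cite[Question 1.1.2]{BvS}, which is close to a conjecture of Dang and Favre \cite{DF}, asks in this case whether $\lambda(f)$ is a weak Perron number of degree at most $2$. The answer is yes. The second one \cite[Question 4.4.6]{BvS}, due to Furter and Poloni, asks whether $(5+\sqrt5)/2$ is a dynamical degree. For tame automorphisms the answer is no: this is the entry $(a,b)=(5,5)$ of the table.

\subsection{Stable conjugates and wild automorphisms}\label{SubSec:IntroStable}
For $\mu\in(\RR_{>0})^3$, we denote by $\deg_\mu$ the weighted degree on $R$ in which $x_i$ has weight $\mu_i$. Following \cite{BvS}, for $h\in\Aut(\A^3)$ we put
\[
\deg_\mu(h)=\max_i\frac{\deg_\mu(h_i)}{\mu_i},
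\]
and we call $h$ \emph{$\mu$-algebraically stable} if $\deg_\mu(h^r)=\deg_\mu(h)^r$ for all $r\ge1$. Theorem~\ref{Thm:Tame} rests on the following result.

\begin{maintheorem}\label{Thm:Stable}
Every $f\in\Tame(\A^3)$ is conjugate in $\Tame(\A^3)$ to an automorphism $h=(h_1,h_2,h_3)$ that has one of the following properties:
\begin{enumerate}
\item\label{Stable1} $h_1\in\kk[x_1]$, or $h_1,h_2\in\kk[x_1,x_2]$;
\item\label{Stable2} $h$ is $\mu$-algebraically stable for some $\mu\in(\RR_{>0})^3$.
\end{enumerate}
\end{maintheorem}

In Case~\ref{Stable1}, $\lambda(f)$ is an integer by \cite[Corollary 2.4.3]{BvS}. In Case~\ref{Stable2}, we have $\lambda(f)=\deg_\mu(h)$, and $\deg(f^r)/\lambda(f)^r$ stays between two positive constants.

One might expect the list of Theorem~\ref{Thm:Tame} to be complete for the whole group $\Aut(\A^3)$. This is far from true. Let $\cQ(N)$ be the set of quadratic weak Perron numbers that have a positive conjugate and trace at most $N$. Its cardinality is asymptotic to $N^3/12$.

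\begin{maintheorem}\label{Thm:Wild}
There is a constant $c>0$ such that the following hold when $N$ tends to infinity.
\begin{enumerate}
\item\label{Wild1} At least $cN^3$ elements of $\cQ(N)$ are dynamical degrees of automorphisms of $\A^3$.
\item\label{Wild2} Only $o(N^3)$ elements of $\cQ(N)$ are dynamical degrees of tame automorphisms of $\A^3$.
\end{enumerate}
\end{maintheorem}

The automorphisms in \ref{Wild1} are explicit. For instance, $(107+\sqrt{7181})/2$ is the dynamical degree of an automorphism of $\A^3$, but of no tame one (Example~\ref{Exa:Wild}). Such an automorphism is not conjugate to a tame automorphism of $\A^3$, even by a birational map.

We do not determine the set of dynamical degrees of $\Aut(\A^3)$. In particular, we do not decide whether $(5+\sqrt5)/2$ comes from a wild automorphism.

\subsection{Results in the literature}
The following was known about the values of dynamical degrees.
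\begin{enumerate}
\item On the complex affine plane, the dynamical degree of an automorphism is an integer \cite{FM}, and that of an endomorphism is an algebraic integer of degree at most $2$ \cite{FJ}.
\item On $\A^3$, the dynamical degrees were classified for automorphisms of degree $2$ \cite{Mae}, for automorphisms of degree $3$ \cite{BvS3}, and for affine-triangular automorphisms \cite{BvS}. Shao and Sun \cite{SS} studied affine-triangular automorphisms of $\A^4$. The examples of \cite{BvS} already realise all the numbers of Theorem~\ref{Thm:Tame}; what we prove is that no others occur.
\item Dang and Favre \cite[Corollary 3]{DF} proved that the dynamical degree of any automorphism of $\A^3$ is an algebraic number of degree at most $6$. Abboud and Xie \cite{AX} extended their method to twisted endomorphisms of affine varieties. In the other direction, Shao \cite{Shao} found an endomorphism of $\A^3$ whose second dynamical degree is transcendental.
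\item Dang \cite{Dang} used the theory of Shestakov and Umirbaev to show that no tame automorphism of the affine quadric threefold has a dynamical degree strictly between $1$ and $4/3$.
\end{enumerate}
There is also a large literature on the triples $(\deg f_1,\deg f_2,\deg f_3)$ and their weighted versions, see for instance \cite{KZ,KurMulti}. In particular, Kara\'s and Zygad{\l}o \cite{KZ} found such triples that occur only for wild automorphisms. Unlike $\lambda(f)$, these triples are not invariant under conjugation.

\subsection{Description of the techniques}\label{SubSec:Techniques}
We work with weighted degrees in all tame coordinate systems at once.

\begin{definition}
A \emph{frame} is a triple $T=(T_1,T_2,T_3)\in\Tame(\A^3)$. A \emph{coordinate} is a member of a frame. Two coordinates are \emph{adjacent} if they are distinct members of one frame.

For a frame $T$ and $\mu\in(\RR_{>0})^3$, we define a degree function $\deg_{T,\mu}$ on $R$ by $\deg_{T,\mu}(p\circ T)=\deg_\mu(p)$. We denote by $\cX$ the set of all these functions, ordered pointwise. For $w\in\cX$, we write
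\[
\gr_w=\bigoplus_{d\ge0}\{p\in R\mid w(p)\le d\}/\{p\in R\mid w(p)<d\},
\]
and we denote by $\ini_w(p)\in\gr_w$ the class of $p\ne0$ in degree $w(p)$.
\end{definition}

Up to scaling, $\cX$ is the space of valuations introduced by Lamy and Przytycki \cite{LP}. Each $\gr_w$ is a graded polynomial ring. By a \emph{variable} of $\gr_w$ we mean a member of a triple of homogeneous generators. Our main tool says that the leading form of a coordinate becomes a power of a variable once the degree function is suitably increased, and that this can be done without changing the degree of any adjacent coordinate.

\begin{mainproposition}\label{Prop:Straight}
Let $\delta\in\cX$ and let $F$ be a coordinate. There exist $w\in\cX$ with $w\ge\delta$ and a variable $X$ of $\gr_w$ such that the following hold for $G=F$ and for every $G$ adjacent to $F$:
\begin{enumerate}
\item $w(G)=\delta(G)$;
\item if $\ini_\delta(F)$ and $\ini_\delta(G)$ are algebraically dependent, then $\ini_w(G)\in\kk[X]$.
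\end{enumerate}
\end{mainproposition}

Proposition~\ref{Prop:Straight} is proven in \S\ref{Sec:Straight}, from two known ingredients that are recalled in \S\ref{Sec:Prelim}. One is Kuroda's weighted version \cite{Kur} of the theorem of Shestakov and Umirbaev. The other is the fact that leading forms of adjacent coordinates are killed by a homogeneous locally nilpotent derivation, which was used to study Newton polytopes in \cite{DHM}. We use that $\kk$ has characteristic zero in connection with both. We have not examined whether Kuroda's recent work \cite{KurP} allows one to remove this assumption.

In \S\ref{Sec:Stable} we prove Theorem~\ref{Thm:Stable} by minimising $\deg_\mu(h)$ over all tame conjugates $h$ of $f$ and all weights $\mu$. This strategy is borrowed from Bestvina's proof \cite{Bes} of the train track theorem of Bestvina and Handel \cite{BH}, with $\cX$ in the role of Outer space. Small changes of the weights reduce the problem to the case where the image of the leading part of $h$ is a curve. That case is handled by Proposition~\ref{Prop:Straight}, which replaces the degree function by one that may be far away.

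The same proof shows that an irrational dynamical degree is an eigenvalue of a matrix of leading exponents. These matrices are described by the next result.

\begin{mainproposition}\label{Prop:Matrices}
Let $\mu\in(\RR_{>0})^3$ have entries that are linearly independent over $\QQ$. Let $F,G$ be adjacent coordinates whose leading monomials for $\deg_\mu$ are $x_1^{m_{11}}x_2^{m_{12}}$ and $x_1^{m_{21}}x_2^{m_{22}}$, and suppose that $M=(m_{ij})$ has non-zero determinant. Then $M$ belongs to the monoid $\cM$ generated by the matrices
\[
E(a,b)=\begin{pmatrix}a&b\\1&0\end{pmatrix},\qquad a,b\in\NN,\ b\ge1.
\]
\end{mainproposition}

Proposition~\ref{Prop:Matrices} and Theorem~\ref{Thm:Tame} are proven in \S\ref{Sec:Matrices}. In \S\ref{Sec:Wild} we combine two automorphisms of Nagata type to obtain matrices outside $\cM$, and we prove Theorem~\ref{Thm:Wild}.

\section{Relations between leading forms}\label{Sec:Prelim}

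\subsection{Graded rings associated to degree functions}
Let $w=\deg_{T,\mu}\in\cX$. The values of $w$ on $R\setminus\{0\}$ form a closed discrete subset of $\RR_{\ge0}$. The ring $\gr_w$ is the polynomial ring in the elements $X_i=\ini_w(T_i)$, of degrees $\mu_i$. For $v\in\cX$ we have
\begin{equation}\label{Eq:Order}
v\le w\iff v(T_i)\le\mu_i\text{ for }i=1,2,3.
\end{equation}
If $v\le w$, the identity of $R$ induces a homomorphism of graded algebras
\[
\pi_{w,v}\colon\gr_w\to\gr_v.
\]
It sends $\ini_w(p)$ to $\ini_v(p)$ if $v(p)=w(p)$, and to $0$ otherwise. So it is injective if and only if $v=w$. These homomorphisms are compatible with composition.

\begin{definition}
A \emph{system of variables} of a positively graded polynomial ring in $n$ indeterminates is an $n$-tuple of homogeneous generators. Its members are called \emph{variables}. A \emph{cusp} of $\gr_w$ is an element $Y_1^a-cY_2^b$, where $(Y_1,Y_2,Y_3)$ is a system of variables, $c\in\kk^*$, and $a,b\ge2$ are coprime.
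\end{definition}

Variables and cusps are irreducible.

\begin{lemma}\label{Lem:Lift}
Let $w=\deg_{T,\mu}$ and let $(Y_1,Y_2,Y_3)$ be a system of variables of $\gr_w$, of degrees $\nu=(\nu_1,\nu_2,\nu_3)$. Write $Y_i=y_i(X_1,X_2,X_3)$ and $T'_i=y_i(T_1,T_2,T_3)$. Then $\nu$ is a permutation of $\mu$, the triple $T'$ is a frame, $w=\deg_{T',\nu}$ and $\ini_w(T'_i)=Y_i$.
\end{lemma}

\begin{proof}
Both systems give homogeneous bases of $\mathfrak m/\mathfrak m^2$, where $\mathfrak m=(X_1,X_2,X_3)$. After reordering, we may thus assume that $\nu=\mu$ and $\mu_1\le\mu_2\le\mu_3$. Each $y_i$ is the sum of a linear form in the variables of weight $\mu_i$ and of a polynomial in the variables of smaller weight. Composing $y=(y_1,y_2,y_3)$ with the inverse of its linear part gives a triangular automorphism, so $y$ is tame. The other assertions hold because $y$ preserves the grading.
\end{proof}

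\begin{remark}\label{Rem:Binomial}
Over the algebraic closure $\overline\kk$, a weighted homogeneous polynomial in two indeterminates $U,V$ is the product of a monomial and of binomials $U^a-cV^b$, with $a,b\ge1$ coprime and $c\ne0$. Hence two non-constant homogeneous elements $u,v\in\gr_w$ are algebraically dependent if and only if $u^a=cv^b$ for some coprime $a,b\ge1$ and some $c\in\kk^*$.
\end{remark}

\subsection{Invariant subrings}

\begin{definition}
An \emph{invariant subring} of $\gr_w$ is the kernel of a non-zero homogeneous locally nilpotent $\kk$-derivation of $\gr_w$.
\end{definition}

We use the following standard facts, for which we refer to \cite[Chapter 1]{Fre}. Let $D\ne0$ be a locally nilpotent derivation of a polynomial ring over $\kk$. The function $\deg_D(p)=\max\{n\mid D^n(p)\ne0\}$ satisfies $\deg_D(pq)=\deg_D(p)+\deg_D(q)$. The kernel of $D$ is algebraically closed in the ring. It is also \emph{factorially closed}: it contains all divisors of its non-zero elements.

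\begin{lemma}\label{Lem:Adjacent}
Let $F,G$ be adjacent coordinates and let $w\in\cX$. Some invariant subring of $\gr_w$ contains both $\ini_w(F)$ and $\ini_w(G)$.
\end{lemma}

\begin{proof}
Choose a frame $(F,G,H)$, and let $D=\partial/\partial H$. A frame that defines $w$ gives a grading of $R$ and identifies $R$ with $\gr_w$. The derivation $D$ is a finite sum of homogeneous derivations; let $\overline D\ne0$ be the one of highest degree $\epsilon$. For each $p\ne0$, the element $\overline D{}^n(\ini_w(p))$ is the homogeneous part of $D^n(p)$ of degree $w(p)+n\epsilon$. So $\overline D$ is locally nilpotent, and it kills $\ini_w(F)$ and $\ini_w(G)$.
\end{proof}

\begin{lemma}\label{Lem:Rigid}
Let $(X,Y,Z)$ be a system of variables of $\gr_w$, and let $A\ne\kk[X,Y]$ be an invariant subring. Each non-constant homogeneous element $q\in A\cap\kk[X,Y]$ is of the form $cU^e$, where $c\in\kk^*$ and $U$ is a variable of $\kk[X,Y]$. In particular, $A$ contains no cusp $X^a-cY^b$.
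\end{lemma}

\begin{proof}
Write $A=\ker(D)$ and extend the scalars to $\overline\kk$. As $A\ne\kk[X,Y]$, the elements $D(X),D(Y)$ are not both zero. All irreducible factors of $q$ are homogeneous and killed by $D$. Two non-proportional factors would be algebraically independent (Remark~\ref{Rem:Binomial}). Then $X$ and $Y$ would be algebraic over the kernel, and hence would lie in it. So $q=cU^e$, where $U$ is $X$, $Y$, or $X^a-c'Y^b$ with $a,b$ coprime and $c'\ne0$.

In the last case, the two terms of $q$ of highest degree in $X$ show that $c,c'\in\kk$. It remains to exclude $a,b\ge2$. The equality
\[
aX^{a-1}D(X)=c'bY^{b-1}D(Y)
\]
would then show that $D(X)$ is a non-zero multiple of $Y$ and that $D(Y)$ is a non-zero multiple of $X$. This gives $\deg_D(X)>\deg_D(Y)>\deg_D(X)$, which is absurd.
\end{proof}

\subsection{The reduction theorem of Shestakov, Umirbaev and Kuroda}

\begin{notation}\label{Not:Frame}
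Fix $\delta\in\cX$, and write $\overline p=\ini_\delta(p)$. Two non-constant polynomials $p,q$ are \emph{parallel} if $\overline p$ and $\overline q$ are algebraically dependent. This is an equivalence relation. For a frame $T$, we put
\[
|T|=\delta(T_1)+\delta(T_2)+\delta(T_3),\qquad \delta_T=\deg_{T,(\delta(T_1),\delta(T_2),\delta(T_3))}.
\]
We have $\delta\le\delta_T$ by \eqref{Eq:Order}. We write $\pi_T=\pi_{\delta_T,\delta}$ and $X_i=\ini_{\delta_T}(T_i)$. The prime ideal $I_T=\ker(\pi_T)\subset\kk[X_1,X_2,X_3]$ is the ideal of relations between $\overline T_1,\overline T_2,\overline T_3$.
\end{notation}

\begin{theorem}[Kuroda]\label{Thm:Kuroda}
Let $T$ be a frame with $I_T\ne0$. For a suitable ordering $T=(F_1,F_2,F_3)$ of its members, one of the following holds.
\begin{enumerate}
\item[{\rm(E)}] There is $p\in\kk[F_1,F_2]$ such that $\delta(F_3-p)<\delta(F_3)$.
\item[{\rm(SU)}] There is a frame $T'=(G_1,G_2,G_3)$ such that $|T'|<|T|$ and
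\begin{gather*}
G_1=F_1+\alpha F_3^2+\gamma F_3,\qquad G_2=F_2+\beta F_3,\\
\delta(F_1)\le\delta(G_1),\qquad\delta(F_2)=\delta(G_2),\qquad\overline G_1^{\,2}\in\kk^*\,\overline G_2^{\,s}
\end{gather*}
for some $\alpha,\beta,\gamma\in\kk$ and some odd integer $s\ge3$.
\end{enumerate}
\end{theorem}

\begin{proof}
After a tame change of coordinates, we have $\delta=\deg_\mu$. The Jacobian determinant of $T$ is a non-zero constant. Its weighted degree is at most $|T|-\sum\mu_i$, and its homogeneous part of that degree is the Jacobian determinant of the $\overline T_i$, which vanishes as $I_T\ne0$. Hence $|T|>\sum\mu_i$. By \cite[Theorem 2.1]{Kur}, $T$ admits an elementary reduction or a Shestakov--Umirbaev reduction for the weight $\mu$. The first case is (E). In the second case, (SU) is given by Conditions (SU1)--(SU3) and Property (P6) of \cite{Kur}.
\end{proof}

\begin{lemma}\label{Lem:SUCusp}
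In Case {\rm(SU)}, the ideal $I_T$ contains a cusp $Y_1^a-cY_2^s$ such that $\pi_T(Y_2)=\overline G_2$.
\end{lemma}

\begin{proof}
The functions $\delta$ and $\delta_T$ agree on $\kk[F_3]$. Since $\delta(G_2)=\delta(F_2)$, we have $\delta(\beta F_3)\le\delta(F_2)$, so $\delta_T(G_2)=\delta(G_2)$. The element $Y_2=\ini_{\delta_T}(G_2)$ thus lies in $X_2+\kk X_3$ and is sent to $\overline G_2$.

If $\delta(G_1)=\delta(F_1)$, the same argument shows that $Y_1=\ini_{\delta_T}(G_1)$ lies in $X_1+\kk[X_3]$ and is sent to $\overline G_1$. Then $(Y_1,Y_2,X_3)$ is a system of variables, and $Y_1^2-cY_2^s\in I_T$ for some $c\in\kk^*$.

If $\delta(G_1)>\delta(F_1)$, then $\overline G_1\in\kk^*\overline F_3^{\,e}$ with $e\in\{1,2\}$. Now $(X_3,Y_2,X_1)$ is a system of variables, and $X_3^{2e}-cY_2^s\in I_T$ for some $c\in\kk^*$. In both cases the exponents are coprime, as $s$ is odd.
\end{proof}

\begin{corollary}\label{Cor:Relations}
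If $T$ is a frame and $I_T\ne0$, then $I_T$ contains a variable or a cusp.
\end{corollary}

\begin{proof}
By Lemma~\ref{Lem:SUCusp}, we only need to consider Case (E). If $F_1$ and $F_2$ are parallel, then $I_T$ contains $X_1^a-cX_2^b$ with $a,b$ coprime (Remark~\ref{Rem:Binomial}), which is a variable or a cusp. Otherwise, the leading form of every non-zero element of $\kk[F_1,F_2]$ lies in $\kk[\overline F_1,\overline F_2]$. As $\overline F_3=\overline p$, the ideal $I_T$ then contains a variable $X_3-q(X_1,X_2)$.
\end{proof}

\section{Classes of coordinates and the proof of Proposition~\ref{Prop:Straight}}\label{Sec:Straight}
In this section we fix $\delta\in\cX$ and use Notation~\ref{Not:Frame}.

\subsection{Minimal frames of a class}

\begin{definition}
A \emph{class} is an equivalence class of coordinates for the equivalence relation generated by ``being adjacent and parallel''. A \emph{minimal frame} of a class $\cC$ is a frame $T$ that has a member in $\cC$, and such that $|T|$ is minimal with this property.
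\end{definition}

Every class has a minimal frame, since the values of $\delta$ are discrete.

\begin{lemma}\label{Lem:Minimal}
Let $T$ be a minimal frame of a class $\cC$, let $P\in\cC$ be a member of $T$, and let $X=\ini_{\delta_T}(P)$. Then $\pi_T$ is injective on every invariant subring of $\gr_{\delta_T}$ that contains $X$.
\end{lemma}

\begin{proof}
Suppose that $A$ is an invariant subring with $X\in A$ and $A\cap I_T\ne0$. Then $I_T\ne0$, and we order $T=(F_1,F_2,F_3)$ as in Theorem~\ref{Thm:Kuroda}. We will use the following observation. If the image of $\pi_T$ has transcendence degree at least $2$, then $I_T$ has height one, so it is generated by any irreducible element $\rho\in I_T$. As $A$ is factorially closed, we then have $\rho\in A$.

\emph{Case {\rm(E)}.} The frame $(F_1,F_2,F_3-p)$ is smaller than $T$, so $F_1,F_2\notin\cC$. Hence $P=F_3$, and $P$ is parallel neither to $F_1$ nor to $F_2$. In particular, the observation applies. Note that $A\ne\kk[X_1,X_2]$, since $X=X_3\in A$.

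Suppose first that $F_1$ and $F_2$ are parallel, so that $\rho=X_1^a-cX_2^b\in I_T$ with $a,b$ coprime. If $a=1$, the frame $(F_1-cF_2^b,F_2,P)$ contradicts the minimality of $T$. The case $b=1$ is excluded in the same way. So $\rho$ is a cusp that lies in $A$, contrary to Lemma~\ref{Lem:Rigid}.

Suppose now that $F_1$ and $F_2$ are not parallel. As in the proof of Corollary~\ref{Cor:Relations}, the ideal $I_T$ contains a variable $\rho=X_3-q(X_1,X_2)$. Then $\rho\in A$, so $q\in A$. By Lemma~\ref{Lem:Rigid}, we have $q=cU^e$ for some system of variables $(U,V)$ of $\kk[X_1,X_2]$. Put $F_1'=U(F_1,F_2)$ and $F_2'=V(F_1,F_2)$. By Lemma~\ref{Lem:Lift}, $(F_1',F_2',P)$ is a frame and $\delta(F_1')+\delta(F_2')\le\delta(F_1)+\delta(F_2)$. Moreover $\overline P=c(\overline{F_1'})^e$, so $F_1'\in\cC$. The frame $(F_1',F_2',P-c(F_1')^e)$ then contradicts the minimality of $T$.

\emph{Case {\rm(SU)}.} As $|T'|<|T|$, we have $G_1,G_2\notin\cC$. The frames $(G_1,F_2,F_3)$ and $(F_1,G_2,F_3)$ show that $P$ is adjacent to $G_1$ or to $G_2$. Since $G_1$ and $G_2$ are parallel, it follows that $P$ is not parallel to $G_2$. Let $\rho=Y_1^a-cY_2^s$ be the cusp of Lemma~\ref{Lem:SUCusp}. The image of $\pi_T$ contains $\overline P$ and $\overline G_2$, so the observation gives $\rho\in A$. By Lemma~\ref{Lem:Rigid}, we get $A=\kk[Y_1,Y_2]$. Hence $\overline P=\pi_T(X)$ lies in $\pi_T(\kk[Y_1,Y_2])$, which is algebraic over $\kk[\overline G_2]$. So $P$ is parallel to $G_2$, a contradiction.
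\end{proof}

\subsection{Propagation inside a class}

\begin{lemma}\label{Lem:Propagation}
Let $\cC,T,P,X$ be as in Lemma~$\ref{Lem:Minimal}$, and put $w=\delta_T$. For each $F\in\cC$, the following hold:
\begin{enumerate}
\item\label{Propa1} $\ini_w(F)\in\kk[X]$ and $w(F)=\delta(F)$;
\item\label{Propa2} if $G$ is adjacent to $F$, then some invariant subring of $\gr_w$ contains both $X$ and $\ini_w(G)$, and $w(G)=\delta(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion~\ref{Propa1} holds for $F=P$. Suppose that it holds for some $F\in\cC$, and let $G$ be adjacent to $F$. By Lemma~\ref{Lem:Adjacent}, an invariant subring $A$ contains $\ini_w(F)$ and $\ini_w(G)$. As $X$ divides $\ini_w(F)$, we have $X\in A$, so $\pi_T$ is injective on $A$ (Lemma~\ref{Lem:Minimal}). In particular $\pi_T(\ini_w(G))\ne0$, which means that $w(G)=\delta(G)$. This proves \ref{Propa2} for $F$.

If $G$ is moreover parallel to $F$, the injectivity of $\pi_T$ on $A$ shows that $\ini_w(G)$ is algebraic over $\kk[X]$, and thus lies in $\kk[X]$. So \ref{Propa1} holds for $G$. As every element of $\cC$ is reached from $P$ by finitely many such steps, the lemma follows.
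\end{proof}

\begin{proof}[Proof of Proposition~$\ref{Prop:Straight}$]
Apply Lemma~\ref{Lem:Propagation} to the class $\cC$ of $F$. A coordinate that is adjacent and parallel to $F$ lies in $\cC$, so both assertions follow.
\end{proof}

\section{Optimal degree functions and the proof of Theorem~\ref{Thm:Stable}}\label{Sec:Stable}
In this section we fix $f\in\Tame(\A^3)$, and we assume that \emph{no conjugate of $f$ in $\Tame(\A^3)$ has Property~\ref{Stable1} of Theorem~$\ref{Thm:Stable}$}.

\subsection{Existence of optimal degree functions}
For $w\in\cX$, let $\theta(w)$ be the least real number such that $w(p\circ f)\le\theta(w)\,w(p)$ for all non-zero $p\in R$. Composition with $f$ induces an algebra endomorphism
\[
\varphi_w\colon\gr_w\to\gr_w,
\]
which sends the class of $p$ in degree $d$ to the class of $p\circ f$ in degree $\theta(w)d$.

Explicitly, write $w=\deg_{T,\mu}$ and $h=T\circ f\circ T^{-1}$. Then $\theta(w)=\deg_\mu(h)$, and $\varphi_w(X_i)=g_i(X_1,X_2,X_3)$, where $g_i$ is the homogeneous part of $h_i$ of weighted degree $\theta(w)\mu_i$. So $g=(g_1,g_2,g_3)$ is the \emph{$\mu$-leading part} of $h$ in the sense of \cite{BvS}. We will simply write $\varphi_w=(g_1,g_2,g_3)$. By Lemma~\ref{Lem:Lift}, this description is available in every system of variables of $\gr_w$. At least one $g_i$ is non-zero. We call $\varphi_w$ \emph{nilpotent} if $g^r=0$ for some $r\ge1$.

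\begin{lemma}[{\cite[Proposition A]{BvS}}]\label{Lem:Criterion}
Let $h\in\Aut(\A^3)$, let $\mu\in(\RR_{>0})^3$, and let $g$ be the $\mu$-leading part of $h$. Then $1\le\lambda(h)\le\deg_\mu(h)$. If $\deg_\mu(h)>1$ and $g^r\ne0$ for all $r\ge1$, then $h$ is $\mu$-algebraically stable and $\lambda(h)=\deg_\mu(h)$.
\end{lemma}

\begin{lemma}\label{Lem:Minimum}
The function $w\mapsto\theta(w)$ has a minimum on $\cX$.
\end{lemma}

\begin{proof}
Put $C=\deg(f)$, which is the value of this function at the usual degree. Let $w=\deg_{T,\mu}$ satisfy $\theta(w)\le C$, and let $h=T\circ f\circ T^{-1}$. After reordering $T$ and rescaling $\mu$, we have $1=\mu_1\le\mu_2\le\mu_3$. Since $h_1\notin\kk[x_1]$, we get $\mu_2\le\deg_\mu(h_1)\le C$. Since $x_3$ occurs in $h_1$ or in $h_2$, we get $\mu_3\le C\mu_2\le C^2$. Therefore $\mu\in[1,C^2]^3$ and $\deg(h)\le C^3$.

So there are only finitely many possibilities for the sets of monomials that occur in $h_1,h_2,h_3$. The number $\deg_\mu(h)$ depends only on these sets and on $\mu$, and it is continuous in $\mu$. The result follows from the compactness of $[1,C^2]^3$.
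\end{proof}

\begin{notation}
We denote this minimum by $\theta$, and we call $w\in\cX$ \emph{optimal} if $\theta(w)=\theta$. The \emph{rank} of an optimal $w$ is the transcendence degree of the image of $\varphi_w$; it is at least $1$.

For any $w=\deg_{T,\mu}\in\cX$, we put $w^+=\deg_{T\circ f,\theta\mu}$. In other words, $w^+(p\circ f)=\theta w(p)$ for all $p\in R$.
\end{notation}

The map $w\mapsto w^+$ preserves the order, and
\begin{equation}\label{Eq:Optimal}
w\text{ is optimal}\iff\theta(w)\le\theta\iff w\le w^+.
\end{equation}
Composition with $f$ gives an isomorphism $\sigma_w\colon\gr_w\to\gr_{w^+}$ that multiplies degrees by $\theta$. If $w$ is optimal, then
\begin{equation}\label{Eq:Factor}
\varphi_w=\pi_{w^+,w}\circ\sigma_w.
\end{equation}

\begin{lemma}\label{Lem:KernelPhi}
If $\theta>1$ and $w$ is optimal, then $\ker(\varphi_w)$ contains a variable or a cusp. In particular, $w$ has rank $1$ or $2$.
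\end{lemma}

\begin{proof}
Write $w=\deg_{T,\mu}$. If $\varphi_w(X_i)=0$ for some $i$, we are done. Otherwise $w(T_i\circ f)=\theta\mu_i$ for all $i$. In Notation~\ref{Not:Frame} with $\delta=w$, this says that $w^+=\delta_{T\circ f}$. The least positive value of $w^+$ is $\theta$ times that of $w$, so $w^+\ne w$, and hence $I_{T\circ f}\ne0$. We conclude by Corollary~\ref{Cor:Relations} and \eqref{Eq:Factor}.
\end{proof}

\subsection{Modifying an optimal degree function}
We first consider small changes of one weight.

\begin{lemma}\label{Lem:Moves}
Let $w=\deg_{T,\mu}$ be optimal, and write $\varphi_w=(g_1,g_2,g_3)$ in the corresponding variables $(X,Y,Z)$. For $\epsilon>0$ small enough, the following hold.
\begin{enumerate}
\item\label{Lower} If $g_3=0$, then $v=\deg_{T,(\mu_1,\mu_2,\mu_3-\epsilon)}$ is optimal, and
\[
\varphi_v=(g_1(X,Y,0),g_2(X,Y,0),0).
\]
\item\label{Raise} If $g_1,g_2,g_3\in\kk[X,Y]$, then $v=\deg_{T,(\mu_1,\mu_2,\mu_3+\epsilon)}$ is optimal, and $\varphi_v=(g_1,g_2,0)$.
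\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=T\circ f\circ T^{-1}$. Each monomial $m$ of $h_i$ satisfies $\deg_\mu(m)\le\theta\mu_i$, with equality exactly when $m$ occurs in $g_i$. The strict inequalities persist after a small change of $\mu_3$. In \ref{Lower}, an equality persists if $m$ does not involve the third variable, and otherwise it becomes a strict inequality. In \ref{Raise}, the equalities persist for $i=1,2$ and become strict inequalities for $i=3$. In both cases $\theta(v)\le\theta$, so $v$ is optimal and $\varphi_v$ is as stated.
\end{proof}

The next lemma is the place where Proposition~\ref{Prop:Straight} is needed.

\begin{lemma}\label{Lem:RankOne}
Suppose that some optimal degree function has rank $1$. Then $\theta$ is an integer, and there is an optimal $v$ such that $\varphi_v$ is not nilpotent.
\end{lemma}

\begin{proof}
Let $w=\deg_{T,\mu}$ be optimal of rank $1$, and put $F_i=T_i\circ f$. Let $J$ be the non-empty set of indices $i$ such that $w(F_i)=\theta\mu_i$. For $i\in J$ we have $\varphi_w(X_i)=\ini_w(F_i)$. As the rank is $1$, any two of these elements are algebraically dependent.

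Apply Proposition~\ref{Prop:Straight} to $\delta=w$ and to one of the $F_i$ with $i\in J$. We obtain $v\in\cX$ with $v\ge w$, and a variable $X$ of $\gr_v$, such that
\[
v(F_i)=w(F_i)\text{ for }i=1,2,3,\qquad\ini_v(F_i)\in\kk[X]\text{ for }i\in J.
\]
Since $v(F_i)\le\theta\mu_i$ for all $i$, we get $w\le v\le w^+\le v^+$ from \eqref{Eq:Order}. So $v$ is optimal by \eqref{Eq:Optimal}, and
\[
\varphi_v=\pi_{w^+,v}\circ\pi_{v^+,w^+}\circ\sigma_v.
\]
The map $\pi_{w^+,v}$ sends the generator $\ini_{w^+}(F_i)$ of $\gr_{w^+}$ to $\ini_v(F_i)$ if $i\in J$, and to $0$ otherwise. Hence the image of $\varphi_v$ is contained in $\kk[X]$.

Suppose that $\varphi_v(X)=0$. We then lower the weight of $X$ as in Lemma~\ref{Lem:Moves}\ref{Lower}. This gives an optimal $v'$ with $\varphi_{v'}=(0,0,0)$, which is impossible. So $\varphi_v(X)=cX^e$ with $c\in\kk^*$ and $e\ge1$. It follows that $\theta=e$ and that $\varphi_v$ is not nilpotent.
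\end{proof}

\begin{lemma}\label{Lem:RankTwo}
Suppose that $\theta>1$ and that all optimal degree functions have rank $2$. Then there is an optimal $w=\deg_{T,\mu}$ such that $\varphi_w$ is not nilpotent. If $\theta\notin\QQ$, we can choose it such that $\mu_1/\mu_2\notin\QQ$ and
\[
\varphi_w=(c_1X^{m_{11}}Y^{m_{12}},\ c_2X^{m_{21}}Y^{m_{22}},\ 0),
\]
where $c_1,c_2\in\kk^*$ and $\det(m_{ij})\ne0$.
\end{lemma}

\begin{proof}
Say that an optimal $w$ is \emph{planar} if, in some system of variables $(X,Y,Z)$, we have $\varphi_w=(g_1,g_2,0)$ with $g_1,g_2\in\kk[X,Y]$. A planar $w$ has all the required properties. Indeed, $g_1$ and $g_2$ are algebraically independent, as the rank is $2$. So $\varphi_w$ restricts to an injective endomorphism of $\kk[X,Y]$ and is not nilpotent. If $\theta\notin\QQ$, then $\mu_1/\mu_2\notin\QQ$, because $\theta\mu_1=\deg_\mu(g_1)\in\NN\mu_1+\NN\mu_2$. The homogeneous polynomials $g_1,g_2$ are then monomials.

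Now take any optimal $w$. If $\ker(\varphi_w)$ contains a variable, Lemma~\ref{Lem:Moves}\ref{Lower} gives a planar degree function. By Lemma~\ref{Lem:KernelPhi}, we may thus assume that $\ker(\varphi_w)$ contains no variable, and that it contains a cusp $\rho=X^a-cY^b$. Then $\ker(\varphi_w)=(\rho)$, since the rank is $2$. By Lemma~\ref{Lem:Lift}, we may write $w=\deg_{T,\mu}$, where $T$ lifts the system of variables $(X,Y,Z)$. Then $\varphi_w=(g_1,g_2,g_3)$ with $g_i=\ini_w(T_i\circ f)$.

Two of the $g_i$ are algebraically independent, and they lie in an invariant subring $A$ by Lemma~\ref{Lem:Adjacent}. The third one is algebraic over them, so $A$ contains the image of $\varphi_w$. If $A=\kk[X,Y]$, Lemma~\ref{Lem:Moves}\ref{Raise} gives an optimal $v$ with $\varphi_v=(g_1,g_2,0)$. This $v$ has rank $1$ because $g_1^a=cg_2^b$, contrary to our assumption. So $A\ne\kk[X,Y]$, and $\rho\notin A$ by Lemma~\ref{Lem:Rigid}. As $A$ is factorially closed, we get $A\cap\ker(\varphi_w)=0$. Hence $\varphi_w$ restricts to an injective endomorphism of $A$, and is not nilpotent.

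It remains to find a planar degree function when $\theta\notin\QQ$. We have $a\mu_1=b\mu_2$ and $\theta\mu_1\in\sum\NN\mu_i$, so $\mu_3/\mu_1\notin\QQ$. Each $g_i$ is therefore of the form $Z^jq(X,Y)$, and $q\in A$. As $a,b\ge2$ are coprime, neither of $\mu_1,\mu_2$ is an integral multiple of the other, so the variables of $\kk[X,Y]$ are the scalar multiples of $X$ and $Y$. By Lemma~\ref{Lem:Rigid}, the $g_i$ are thus monomials. Since $A$ is factorially closed and different from $\gr_w$, one of $X,Y,Z$ occurs in none of them. Raising its weight as in Lemma~\ref{Lem:Moves}\ref{Raise} gives a planar degree function.
\end{proof}

\subsection{The stable conjugate}

\begin{proposition}\label{Prop:Stable}
There exist a conjugate $h$ of $f$ in $\Tame(\A^3)$ and $\mu\in(\RR_{>0})^3$ such that $h$ is $\mu$-algebraically stable and $\deg_\mu(h)=\lambda(f)$.

If $\lambda(f)\notin\ZZ$, we can moreover arrange that $\mu_1/\mu_2\notin\QQ$, and that for $i=1,2$ the leading form of $h_i$ for $\deg_\mu$ is a monomial $c_ix_1^{m_{i1}}x_2^{m_{i2}}$ of weighted degree $\lambda(f)\mu_i$, with $\det(m_{ij})\ne0$.
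\end{proposition}

\begin{proof}
If $\theta=1$, take any optimal $w=\deg_{T,\mu}$ and put $h=T\circ f\circ T^{-1}$. For each $r\ge1$ we have $1\le\deg_\mu(h^r)\le\deg_\mu(h)^r=1$. So $h$ is $\mu$-algebraically stable and $\lambda(f)=1$.

Suppose that $\theta>1$. By Lemmas~\ref{Lem:KernelPhi}, \ref{Lem:RankOne} and~\ref{Lem:RankTwo}, there is an optimal $w=\deg_{T,\mu}$ such that $\varphi_w$ is not nilpotent. By Lemma~\ref{Lem:Criterion}, $h=T\circ f\circ T^{-1}$ is $\mu$-algebraically stable and $\lambda(f)=\theta$.

For some $i$, the elements $\varphi_w^r(X_i)$ are non-zero for all $r$. Their degrees $\theta^r\mu_i$ lie in the finitely generated group $\sum\ZZ\mu_j$, so $\theta$ is an algebraic integer. If $\theta\notin\ZZ$, we thus have $\theta\notin\QQ$. Then no optimal degree function has rank $1$ (Lemma~\ref{Lem:RankOne}), and the second part of Lemma~\ref{Lem:RankTwo} gives the last assertion.
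\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Stable}$]
If no tame conjugate of $f$ has Property~\ref{Stable1}, then Proposition~\ref{Prop:Stable} provides one that has Property~\ref{Stable2}.
\end{proof}

\section{Matrices of leading exponents and the proof of Theorem~\ref{Thm:Tame}}\label{Sec:Matrices}

\subsection{Factorisation of the matrices}

\begin{proof}[Proof of Proposition~$\ref{Prop:Matrices}$]
We may assume that $\kk$ is algebraically closed. We use Notation~\ref{Not:Frame} with $\delta=\deg_\mu$, and identify $\gr_\delta$ with $R$. By the assumption on $\mu$, each leading form $\overline p$ is a monomial, and it is determined up to a scalar by $\delta(p)$. We write $M(F,G)$ for the matrix $M$ of the statement, and argue by induction on $\delta(F)+\delta(G)$, which ranges over a closed discrete subset of $\RR_{\ge0}$. Exchanging $F$ and $G$ multiplies $M$ on the left by the involution $E(0,1)$, so we are free to do so.

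Choose a frame $T=(F,G,H)$ with $\delta(H)$ minimal. Then
\begin{equation}\label{Eq:Hminimal}
\delta(H)\notin\NN\delta(F)+\NN\delta(G),
\end{equation}
since otherwise we could lower $\delta(H)$ by subtracting a term $cF^iG^j$ from $H$. If $I_T=0$, then $\delta_T=\delta$, so the monomials $\overline F,\overline G,\overline H$ generate $R$. In this case $M$ is a permutation matrix and lies in $\cM$. We now assume that $I_T\ne0$. Note that $F$ and $G$ are not parallel, as $\det(M)\ne0$.

\emph{Case $1$: $H$ is parallel neither to $F$ nor to $G$.} We claim that one of $\delta(F),\delta(G),\delta(H)$ is a linear combination of the other two with coefficients in $\NN$. Otherwise, the only variables of $\gr_{\delta_T}$ are the scalar multiples of $X_1,X_2,X_3$. The ideal $I_T$ contains none of these. It contains no cusp either, since no two members of $T$ are parallel. This contradicts Corollary~\ref{Cor:Relations}.

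By \eqref{Eq:Hminimal}, we may thus assume that $\delta(F)=a\delta(G)+b\delta(H)$ with $a,b\in\NN$. Then $\overline F\in\kk^*\overline G{}^a\overline H{}^b$, and $a,b\ge1$ because $F$ is parallel neither to $G$ nor to $H$. Hence $\overline H\in\kk[x_1,x_2]$, and
\[
M(F,G)=E(a,b)\,M(G,H),\qquad\delta(H)<\delta(F).
\]
We conclude by induction.

\emph{Case $2$: $H$ is parallel to $F$ or to $G$}, say to $F$. Then $F$ and $H$ lie in the same class $\cC$. Let $T'=(P,Q,S)$ be a minimal frame of $\cC$ with $P\in\cC$. Put $w=\delta_{T'}$, and let $(X,Y,Z)$ be the corresponding variables of $\gr_w$. By Lemma~\ref{Lem:Propagation}\ref{Propa1}, we have $\delta(F)=e\delta(P)$ and $\delta(H)=e'\delta(P)$ for some positive integers $e,e'$. By \eqref{Eq:Hminimal}, we get $e\ge2$.

By Lemma~\ref{Lem:Propagation}\ref{Propa2}, the element $q=\ini_w(G)$ lies in an invariant subring $A$ that contains $X$, and $\pi_{T'}(q)=\overline G$. We claim that $q$ is a monomial. Each monomial of $q$ is sent by $\pi_{T'}$ to a non-zero scalar multiple of $\overline G$. So
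\[
\pi_{T'}\big(q(t_1X,t_2Y,t_3Z)\big)=\ell(t_1,t_2,t_3)\,\overline G
\]
for a polynomial $\ell$ that has as many terms as $q$. If there were at least two terms, $\ell$ would vanish at some point $t\in(\kk^*)^3$. The image of $A$ under the diagonal automorphism given by $t$ would be an invariant subring that contains $X$ and a non-zero element of $I_{T'}$. This contradicts Lemma~\ref{Lem:Minimal}, and proves the claim.

As $A$ is factorially closed, contains $X$ and is different from $\gr_w$, the monomial $q$ does not involve both $Y$ and $Z$. After exchanging $Q$ and $S$ if necessary, we obtain
\[
\overline F\in\kk^*\overline P{}^e,\qquad\overline G\in\kk^*\overline P{}^i\,\overline Q{}^j,
\]
where $i\ge0$, and $j\ge1$ because $F$ and $G$ are not parallel. Hence $\overline P,\overline Q\in\kk[x_1,x_2]$, and
\[
M(F,G)=\begin{pmatrix}e&0\\i&j\end{pmatrix}M(P,Q)=E(0,e)\,E(i,j)\,M(P,Q).
\]
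As $e\ge2$, we have $\delta(P)+\delta(Q)<\delta(F)+\delta(G)$, and we conclude by induction.
\end{proof}

\subsection{The list of dynamical degrees}

\begin{lemma}\label{Lem:Trace}
The characteristic polynomial of each $M\in\cM$ is of the form $x^2-ax+rs$, where $a,r,s\in\ZZ$, $a\ge0$, $r\ge1$ and $r+s\le a$.
\end{lemma}

\begin{proof}
Write $M=E(a_1,b_1)\cdots E(a_n,b_n)$, and let $a\ge0$ be its trace. Its determinant is $(-1)^nb_1\cdots b_n$. If $n$ is odd, we take $r=1$ and $s=\det(M)\le-1$. If $n$ is even, we take $r=b_1b_3\cdots b_{n-1}$ and $s=b_2b_4\cdots b_n$. Each entry of $M$ is at least the corresponding entry of
\[
E(0,b_1)\cdots E(0,b_n)=\begin{pmatrix}r&0\\0&s\end{pmatrix},
\]
so $a\ge r+s$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Tame}$]
Let $f\in\Tame(\A^3)$. If $\lambda(f)$ is an integer, it belongs to the list, with $a=\lambda(f)$, $r=1$ and $s=0$. Suppose that it is not. An automorphism with Property~\ref{Stable1} of Theorem~\ref{Thm:Stable} has an integral dynamical degree \cite[Corollary 2.4.3]{BvS}, so the assumption of \S\ref{Sec:Stable} is satisfied. Let $h$, $\mu$ and $M=(m_{ij})$ be given by Proposition~\ref{Prop:Stable}. The positive vector $(\mu_1,\mu_2)$ is an eigenvector of the non-negative matrix $M$ for the eigenvalue $\lambda(f)$. So $\lambda(f)$ is the largest root of the characteristic polynomial of $M$.

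The leading forms of $h_1$ and $h_2$ are monomials, so they are not affected by a small change of $\mu_3$. As $\mu_1/\mu_2\notin\QQ$, such a change can make $\mu_1,\mu_2,\mu_3$ linearly independent over $\QQ$. Proposition~\ref{Prop:Matrices} then gives $M\in\cM$, and $\lambda(f)$ belongs to the list by Lemma~\ref{Lem:Trace}.

Conversely, let $\lambda$ be the largest root of $x^2-ax+rs$, with $a,r,s$ as in the theorem. If $s\le0$, put $b=-rs$. Then $(a,b)\ne(0,0)$, and $\lambda$ is the dynamical degree of
\[
(x_3+x_1^ax_2^b,\ x_1,\ x_2)
\]
by \cite[Theorem 1]{BvS}. This covers all positive integers, and thus also the case where $s\ge1$ and $a=r+s$. If $s\ge1$ and $t=a-r-s\ge1$, then $\lambda$ is the dynamical degree of
\[
\big(x_2+x_1^rx_3^t,\ x_3,\ x_1+x_3^s(x_2+x_1^rx_3^t)\big)
\]
by \cite[Lemma 4.4.3]{BvS}. Both automorphisms are products of permutations and triangular automorphisms, so they are tame.
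\end{proof}

\section{Wild automorphisms and the proof of Theorem~\ref{Thm:Wild}}\label{Sec:Wild}

\subsection{An explicit family}
Fix $m\ge2$ and put $B=x_1x_2-x_3^m$. The derivation $D=x_1\,\partial/\partial x_3+mx_3^{m-1}\,\partial/\partial x_2$ is locally nilpotent and kills $x_1$ and $B$. For each $u\ge2$, the exponential of $x_1^{u-2}BD$ is therefore an automorphism, of Nagata type, that preserves $x_1$ and $B$. It is equal to
\[
\nu_u=\left(x_1,\ \frac{B+(x_3+x_1^{u-1}B)^m}{x_1},\ x_3+x_1^{u-1}B\right).
\]
Between two such automorphisms we insert an elementary one. The term that it adds is too small to change the leading form of any component, but large enough to change the leading form of the pull-back of $B$.

\begin{proposition}\label{Prop:Family}
Let $m,d,n,u,e$ be integers such that
\begin{equation}\label{Eq:Parameters}
2\le m<d<2m,\qquad n\ge2m,\qquad u\ge2,\qquad0\le e<(2m-d)u.
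\end{equation}
Define successively
\begin{align*}
t&=x_3+x_1^{u-1}B,& C&=B+x_1^{e+1}t^{d-m},& y&=(C+t^m)/x_1,\\
t'&=t+yC,& z&=(C+t'^{\,m})/y.
\end{align*}
Then $f=(t',\,z+y^n,\,y)$ is an automorphism of $\A^3$, and $\lambda(f)$ is the largest root of
\[
x^2-(e+du+nm)\,x+n(em+d).
\]
\end{proposition}

\begin{proof}
The triple $(x_1,y,t)$ is obtained from $\nu_u$ by adding $x_1^et^{d-m}$ to the second component, so it is an automorphism. Since $yx_1-t^m=C$, we have $\nu_2\circ(y,x_1,t)=(y,z,t')$. Hence $(y,z,t')$ is an automorphism, and so is $f$.

The matrix
\[
M=\begin{pmatrix}e+du&d\\n(mu-1)&nm\end{pmatrix}
\]
has positive entries, and its characteristic polynomial is the one in the statement. Let $\theta>1$ be its largest eigenvalue, and let $(1,\mu_2)$ be a corresponding eigenvector, with $\mu_2>0$. Put $\mu=(1,\mu_2,\mu_2/n)$ and $\tau=u+\mu_2>2$. The eigenvector equations read
\[
\theta=e+d\tau,\qquad\theta\mu_2=n(m\tau-1).
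\]
We now compute the leading forms for $\deg_\mu$.
\begin{enumerate}
\item As $m\mu_3<\mu_2$, the leading form of $B$ is $x_1x_2$. The leading form of $t$ is then $x_1^ux_2$, of degree $\tau$.
\item As $d>m$, the leading form of $C$ is that of $x_1^{e+1}t^{d-m}$. Its degree is $\kappa=e+1+(d-m)\tau$. Since $e+1\le(2m-d)u<(2m-d)\tau$, we have $\kappa<m\tau$.
\item Consequently, the leading form of $y$ is $x_1^{mu-1}x_2^m$, of degree $m\tau-1=\theta\mu_3$.
\item The leading form of $t'$ is that of $yC$, namely $x_1^{e+du}x_2^d$. Its degree is $\theta=m\tau-1+\kappa<2m\tau-1$.
\item As $\kappa<m\theta$, the degree of $z$ is $m\theta-(m\tau-1)$. This is less than $n(m\tau-1)$, because
\[
(n+1)(m\tau-1)\ge(2m+1)(m\tau-1)=m(2m\tau-1)+(m\tau-m-1)>m\theta.
\]
So the leading form of $z+y^n$ is that of $y^n$, of degree $\theta\mu_2$.
\end{enumerate}
Thus $\deg_\mu(f)=\theta$, and the three components of the $\mu$-leading part $g$ of $f$ are non-zero monomials. The same is then true for each $g^r$, and Lemma~\ref{Lem:Criterion} gives $\lambda(f)=\theta$.
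\end{proof}

\begin{example}\label{Exa:Wild}
Take $(m,d,n,u,e)=(4,5,11,8,23)$. Then $\lambda(f)=(107+\sqrt{7181})/2$, whose minimal polynomial is $x^2-107x+1067$. As $1067=11\cdot97$, each factorisation $1067=rs$ with $r\ge1$ satisfies $r+s\ge108$. By Theorem~\ref{Thm:Tame}, no tame automorphism of $\A^3$ has this dynamical degree.
\end{example}

\subsection{Counting the dynamical degrees}
The next lemma shows that different parameters in Proposition~\ref{Prop:Family} do not give the same polynomial too often.

\begin{lemma}\label{Lem:Count}
There is an absolute constant $c_0>0$ with the following property. Let $n,K$ be positive integers with $n\ge10K$, and let $\Omega$ be the set of $(m,d,u,e)\in\ZZ^4$ such that
\[
4K<m\le5K<d\le6K,\qquad n<u\le2n,\qquad0\le e<nK.
\]
Then the map $(m,d,u,e)\mapsto(e+du+nm,\ em+d)$ takes at least $c_0n^2K^3$ values on $\Omega$.
\end{lemma}

\begin{proof}
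The set $\Omega$ has $n^2K^3$ elements. By the Cauchy--Schwarz inequality, it suffices to show that there are $O(n^2K^3)$ pairs of elements $(m,d,u,e)$, $(m',d',u',e')$ of $\Omega$ such that
\begin{equation}\label{Eq:Coincidence}
em+d=e'm'+d',\qquad e+du+nm=e'+d'u'+nm'.
\end{equation}
If $m=m'$, the two elements are equal, since $|d-d'|<m$. So we fix $m\ne m'$ and $d,d'$, and put
\[
g=\gcd(m,m'),\qquad\ell=\gcd(d,d'),\qquad q=\gcd\big(\ell,(m-m')/g\big).
\]

The first equation in \eqref{Eq:Coincidence} has no solution unless $g$ divides $d-d'$. Its solutions are then of the form $(e,e')=(e_0+jm'/g,\ e_0'+jm/g)$, where the integer $j$ ranges over an interval of length at most $ng$. The second equation, taken modulo $\ell$, determines $j$ modulo $\ell/q$. As $\ell\le n$, this leaves at most $2ngq/\ell$ values of $j$. For each of them, the second equation determines $u$ modulo $d'/\ell$, and $u$ determines $u'$. This leaves at most $2n\ell/d'\le n\ell/K$ pairs $(u,u')$. Altogether, \eqref{Eq:Coincidence} has at most $2n^2gq/K$ solutions $(u,e,u',e')$.

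We now fix $g$ and $q$, and count the quadruples $(m,m',d,d')$ for which there are solutions. As $gq$ divides $m-m'\ne0$, we have $gq<K$. Moreover,
\[
g\mid m,\qquad m'\equiv m\pmod{gq},\qquad q\mid d,\qquad d'\equiv d\pmod{\lcm(g,q)}.
\]
Since $\lcm(g,q)\ge\sqrt{gq}$, the number of quadruples is at most
\[
\frac{2K}{g}\cdot\frac{2K}{gq}\cdot\frac{2K}{q}\cdot\frac{2K}{\sqrt{gq}}=\frac{16K^4}{(gq)^{5/2}}.
\]
The number of solutions of \eqref{Eq:Coincidence} with $m\ne m'$ is thus at most
\[
32\,n^2K^3\sum_{g,q\ge1}(gq)^{-3/2},
\]
and the series converges.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Wild}$]
Through the minimal polynomial $x^2-ax+b$, we identify $\cQ(N)$ with the set of pairs of positive integers $(a,b)$ such that $a\le N$ and $a^2-4b$ is positive and not a square.

\ref{Wild1}: Put $L=N/18$. Let $n$ be a prime number with $L^{3/5}\le n\le L^{4/5}$, and let $K=\lfloor L/n\rfloor$. For large $N$, we have $n\ge10K$ and $K\ge L/(2n)$. The elements of the set $\Omega$ of Lemma~\ref{Lem:Count} satisfy \eqref{Eq:Parameters}, because $2m\le10K\le n$ and $2m-d>2K$. They also satisfy $e+du+nm\le18nK\le N$.

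By Proposition~\ref{Prop:Family} and Lemma~\ref{Lem:Count}, we obtain at least $c_0L^3/(8n)$ pairs of positive integers $(a,b)$ with the following properties: $a\le N$, the prime $n$ divides $b$, and $x^2-ax+b$ has real roots, the largest of which is the dynamical degree of an automorphism of $\A^3$. As $b\le N^2$, for large $N$ each pair arises from at most three of the primes $n$. By Mertens' theorem, the sum of $1/n$ over these primes tends to $\log(4/3)$. So the total number of pairs obtained is at least a positive constant times $N^3$. At most $N^2$ of them give a polynomial with integral roots, and the others belong to $\cQ(N)$.

\ref{Wild2}: If $(a,b)\in\cQ(N)$ comes from a tame automorphism, Theorem~\ref{Thm:Tame} gives $b=rs$ with $1\le r,s\le N$. By the multiplication table theorem of Erd\H{o}s \cite{Erd} (see also \cite{Ford}), the number of integers of this form is $o(N^2)$. As there are at most $N$ choices for $a$, the result follows.
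\end{proof}

Theorem~\ref{Thm:Wild} shows that a classification for the whole group $\Aut(\A^3)$ has to look quite different from Theorem~\ref{Thm:Tame}. The numbers given by Proposition~\ref{Prop:Family} are all fairly large, so they do not settle the remaining part of the question of Furter and Poloni.

\begin{question}
Is $(5+\sqrt5)/2$ attained by a wild automorphism of $\A^3$? Does the proportion of elements of $\cQ(N)$ that are dynamical degrees of automorphisms of $\A^3$ tend to $1$?
\end{question}

\begin{thebibliography}{BvS22b}

\bibitem[AX26]{AX}
M.~Abboud and J.~Xie, \emph{Dynamical degrees of twisted rational maps}, arXiv:2608.09275.

\bibitem[Bes11]{Bes}
M.~Bestvina, \emph{A Bers-like proof of the existence of train tracks for free group automorphisms}, Fund. Math. \textbf{214} (2011), 1--12.

\bibitem[BH92]{BH}
M.~Bestvina and M.~Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. (2) \textbf{135} (1992), 1--51.

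\bibitem[BvS22a]{BvS}
J.~Blanc and I.~van Santen, \emph{Dynamical degrees of affine-triangular automorphisms of affine spaces}, Ergodic Theory Dynam. Systems \textbf{42} (2022), 3551--3592; arXiv:1912.01324.

\bibitem[BvS22b]{BvS3}
J.~Blanc and I.~van Santen, \emph{Automorphisms of the affine $3$-space of degree $3$}, Indiana Univ. Math. J. \textbf{71} (2022); arXiv:1912.02144.

\bibitem[Dan24]{Dang}
N.-B. Dang, \emph{Degree growth for tame automorphisms of an affine quadric threefold}, Algebra Number Theory \textbf{18} (2024); arXiv:1810.09094.

\bibitem[DF21]{DF}
N.-B. Dang and C.~Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. (2) \textbf{194} (2021), 299--359.

\bibitem[DHM01]{DHM}
H.~Derksen, O.~Hadas and L.~Makar-Limanov, \emph{Newton polytopes of invariants of additive group actions}, J. Pure Appl. Algebra \textbf{156} (2001), 187--197.

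\bibitem[Erd60]{Erd}
P.~Erd\H{o}s, \emph{An asymptotic inequality in the theory of numbers}, Vestnik Leningrad. Univ. \textbf{15} (1960), 41--49.

\bibitem[FJ07]{FJ}
C.~Favre and M.~Jonsson, \emph{Eigenvaluations}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{40} (2007), 309--349.

\bibitem[For08]{Ford}
K.~Ford, \emph{The distribution of integers with a divisor in a given interval}, Ann. of Math. (2) \textbf{168} (2008), 367--433.

\bibitem[Fre17]{Fre}
G.~Freudenburg, \emph{Algebraic theory of locally nilpotent derivations}, second ed., Encyclopaedia of Mathematical Sciences, vol.~136, Springer, 2017.

\bibitem[FM89]{FM}
S.~Friedland and J.~Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems \textbf{9} (1989), 67--99.

\bibitem[KZ11]{KZ}
M.~Kara\'s and J.~Zygad{\l}o, \emph{On multidegrees of tame and wild automorphisms of $\mathbb C^3$}, J. Pure Appl. Algebra \textbf{215} (2011); arXiv:0911.5468.

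\bibitem[Kur10]{Kur}
S.~Kuroda, \emph{Shestakov--Umirbaev reductions and Nagata's conjecture on a polynomial automorphism}, Tohoku Math. J. (2) \textbf{62} (2010), 75--115; arXiv:0801.0117.

\bibitem[Kur13]{KurMulti}
S.~Kuroda, \emph{Weighted multidegrees of polynomial automorphisms over a domain}, arXiv:1305.0093.

\bibitem[Kur26]{KurP}
S.~Kuroda, \emph{Nagata's conjecture on a polynomial automorphism in positive characteristic}, arXiv:2609.14611.

\bibitem[LP21]{LP}
S.~Lamy and P.~Przytycki, \emph{Presqu'un immeuble pour le groupe des automorphismes mod\'er\'es}, Ann. H. Lebesgue \textbf{4} (2021), 605--651.

\bibitem[Mae01]{Mae}
K.~Maegawa, \emph{Classification of quadratic polynomial automorphisms of $\mathbb C^3$ from a dynamical point of view}, Indiana Univ. Math. J. \textbf{50} (2001), 935--951.

\bibitem[Sha26]{Shao}
E.~Shao, \emph{A polynomial map of affine three-space with transcendental second dynamical degree}, arXiv:2612.45025.

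\bibitem[SS25]{SS}
E.~Shao and X.~Sun, \emph{Dynamical degrees of affine-triangular automorphisms in dimension four}, arXiv:2509.14584.

\bibitem[SU04]{SU}
I.~P. Shestakov and U.~U. Umirbaev, \emph{The tame and the wild automorphisms of polynomial rings in three variables}, J. Amer. Math. Soc. \textbf{17} (2004), 197--227.

\end{thebibliography}

\end{document}
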